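\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}

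\title{$\mathcal{Z}$-stability of crossed products of $C^*$-algebras
with finite radius of comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital simple separable nuclear stably finite
infinite dimensional $C^*$-algebra with finite radius of comparison,
and let $(\alpha,u)$ be any cocycle action on $A$ of a countable amenable
group $\Gamma$. We prove
$\rc(A\rtimes_{(\alpha,u)}\Gamma)\leq\rc(A)/\nu$,
where $\nu$ is the least size of a $\Gamma$-orbit of characters
of the central sequence algebra of $A$.
If there is no finite orbit and the action is outer,
then the crossed product is $\cZ$-stable, whether or not $A$ is.
The bound is attained for every value of $\nu$.
It also shows that amenable groups never increase the radius of comparison
of such algebras, which settles the separable nuclear case
of a question of Asadi-Vasfi, Hirshberg and Seth.
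\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper takes up the question, studied by H. Matui and Y. Sato
in \cite{MS14}, of when a twisted crossed product absorbs
the Jiang-Su algebra $\cZ$.
Let $A$ be a unital, simple, separable, nuclear, stably finite,
infinite dimensional $C^*$-algebra, and let $(\alpha,u)$ be a cocycle action
on $A$ of a countable discrete amenable group $\Gamma$.
The main theorem of \cite{MS14} says that $A\rtimes_{(\alpha,u)}\Gamma$
is $\cZ$-stable if $A$ is $\cZ$-stable and has finitely many extremal traces,
$\Gamma$ is elementary amenable and $(\alpha,u)$ is strongly outer.
The assumptions on the group, the action and the traces were relaxed
in \cite{Sa,Sz,GHV,SW25}.
A recent preprint of OpenAI \cite{O1} removes all three for genuine actions,
and E. Gardella \cite{G} treats amenable actions of arbitrary countable groups.
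The hypothesis which remains is the $\cZ$-stability of $A$.
These works cannot avoid it, since they show that
the action itself absorbs the trivial action on $\cZ$.

Our aim is to weaken this last hypothesis.
The failure of $\cZ$-stability is measured by
the radius of comparison $\rc(A)\in[0,\infty]$ of A. S. Toms \cite{T06}:
by \cite{R04} and the solution of the Toms-Winter conjecture
\cite{O2,Th,EHSSTW}, $A$ is $\cZ$-stable exactly when $\rc(A)=0$.
It is also detected by the characters of the central sequence algebra
$A_\omega$, which were studied by E. Kirchberg and M. R\o rdam \cite{KR15}:
by \cite{O3}, $A$ is $\cZ$-stable exactly when there are none.
The group $\Gamma$ permutes these characters.
Write $\nu(\alpha)$ for the least size of an orbit,
with $\nu(\alpha)=\infty$ if no orbit is finite.
Whenever $\rc(A)<\infty$, we prove
\begin{equation}\label{bound}
\rc(A\rtimes_{(\alpha,u)}\Gamma)\leq\frac{\rc(A)}{\nu(\alpha)}
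\end{equation}
(Theorem \ref{main}). Nothing is assumed about outerness or about the traces.
We deduce that $A\rtimes_{(\alpha,u)}\Gamma$ is $\cZ$-stable
if $\rc(A)<\infty$, the action is outer and $\nu(\alpha)=\infty$
(Corollary \ref{outer>Z}).
Thus `radius zero and no characters' may be replaced by
`finite radius and no finite orbit of characters'.
The new hypothesis holds, for instance, for all automorphisms
with finite Rokhlin dimension or with the tracial Rokhlin property
of an algebra with finite radius of comparison (Corollary \ref{Rokhlin}).
For $\rc(A)<\infty$ we also give a necessary and sufficient condition
for a simple crossed product to be $\cZ$-stable (Theorem \ref{iff}).

Let us compare this with earlier work on algebras which are not $\cZ$-stable.
M. A. Asadi-Vasfi, N. Golestani and N. C. Phillips \cite{AGP} obtained
the bound $\rc(A)/\lvert\Gamma\rvert$ for finite group actions with
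the weak tracial Rokhlin property, without assuming nuclearity;
see also \cite{AP}.
Asadi-Vasfi \cite{A} found outer finite group actions
which leave the radius unchanged.
I. Hirshberg \cite{Hi} gave an example of a simple AH algebra which is not
$\cZ$-stable but has a $\cZ$-stable crossed product by $\Z$.
Asadi-Vasfi, Hirshberg and A. Seth constructed examples for $\Z^d$ and asked
whether an outer action of an amenable group on a simple unital stably finite
$C^*$-algebra can increase the radius of comparison
\cite[Question 1.3]{AHS}.
By \eqref{bound}, this is impossible for separable nuclear algebras.
Our method does not apply without nuclearity.

The proof has two parts.
In Section 3 we show that $\rc(A)<\infty$ already gives
central, $\Gamma$-invariant matrix algebras up to errors which are
small in all traces (Theorem \ref{McDuff}).
In Section 4 we use them to reduce comparison in the crossed product
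to a question about a single small element of $A$,
and we answer that question by cutting the element with central sequences
and moving the pieces by $\Gamma$.
The 2026 preprints cited above are not used as black boxes in these proofs.
Section 5 deals with outer actions of non-amenable groups.
There, if $\rc(A)<\infty$, a nuclear reduced crossed product
is always $\cZ$-stable (Theorem \ref{nonamenable}).

In Section 6 we show that the results are sharp.
For each $n\in\N\cup\{\infty\}$ there is a strongly outer action of $\Z$
on an algebra with a unique trace such that $\rc(A)=1$, $\nu(\alpha)=n$
and equality holds in \eqref{bound} (Theorem \ref{sharp}).
In particular, strong outerness cannot replace the condition on orbits.
Neither finiteness of $\rc(A)$ nor outerness can be deleted from
Corollary \ref{outer>Z} (Proposition \ref{infinite}, Remark \ref{lamp}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
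\section{Preliminaries}

\subsection{Notations}

For a unital $C^*$-algebra $D$, we write $T(D)$ for its tracial states,
$U(D)$ for its unitary group, and $\Her(a)$ for the hereditary subalgebra
generated by $a\geq0$.
Traces are extended to $D\otimes\mathcal K$ without normalization,
and $d_\tau(a)=\lim_n\tau(a^{1/n})$.
We fix a free ultrafilter $\omega$ on $\N$.
As in \cite{MS14}, $D^\omega$ is the norm ultrapower and
$D_\omega=D^\omega\cap D'$.

\emph{The letter $A$ always denotes a unital, simple, separable, nuclear,
stably finite, infinite dimensional $C^*$-algebra.}
Then $T(A)\neq\emptyset$, and by Glimm's halving lemma,
for any $\delta>0$ there is a non-zero $a\in A_+$ with
$d_\tau(a)\leq\delta$ for all $\tau\in T(A)$.
Put $\lVert a\rVert_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$ and
\[
J=\{(x_n)_n\in A^\omega\mid\lim_{n\to\omega}\lVert x_n\rVert_2=0\},\quad
\cN=A^\omega/J,\quad \cM=\cN\cap A'.
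\]
Let $\rho:A^\omega\to\cN$ be the quotient map.
Let $T_\omega$ be the set of limit traces
$(x_n)_n\mapsto\lim_\omega\tau_n(x_n)$ on $\cN$, where $\tau_n\in T(A)$.
For $x\in\cN$ and $p=1,2$ we put
$\lVert x\rVert_p=\sup_{\tau\in T_\omega}\tau(\lvert x\rvert^p)^{1/p}$.
Automorphisms of $A$ act on all these algebras and permute $T_\omega$.
By a diagonal argument we mean an application of
Kirchberg's $\ep$-test \cite[Lemma 3.1]{KR14}.

\subsection{The radius of comparison}

Let $D$ be unital and nuclear with $T(D)\neq\emptyset$.
The Cuntz semigroup $\Cu(D)$ consists of the classes $[a]$ of
positive elements of $D\otimes\mathcal K$, ordered by
Cuntz subequivalence $\precsim$.
One writes $x\ll[a]$ if $x\leq[(a-\ep)_+]$ for some $\ep>0$.
If $a\precsim b$ and $\ep>0$, then $(a-\ep)_+=v^*v$
for some $v$ with $vv^*\in\Her(b)$.
We need two further general properties
(\cite[Section 7]{RW}, \cite[Proposition 5.1.1]{Rob}).
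\begin{itemize}
\item[(O5)] If $x'\ll x\leq y$, then $x'+z\leq y\leq x+z$ for some $z$.
\item[(O6)] If $x'\ll x\leq y+z$, then $x'\leq e+f$
for some $e\leq x,y$ and $f\leq x,z$.
\end{itemize}
For $x=[a]$, the function $\hat x(\tau)=d_\tau(a)$ on $T(D)$
is lower semicontinuous.
Inequalities between such functions are meant pointwise.
If $f$ is continuous and $f<\hat y$, then by compactness
$f<\hat y'$ for some $y'\ll y$.

\begin{definition}[\cite{T06}]
For $r>0$, the algebra $D$ has $r$-comparison if
$\hat x+r<\hat y$ implies $x\leq y$ for $x,y\in\Cu(D)$.
The infimum of such $r$ is denoted by $\rc(D)$.
\end{definition}

Quasitraces on $D$ are traces \cite{H14}, and by the compactness remark
it is enough to test elements of matrix algebras over $D$.
So this agrees with the usual definition.
We have $\rc(M_N(D))=\rc(D)/N$.
For simple $D$, the equality $\rc(D)=0$ means that $D$ has strict comparison.

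\begin{lemma}\label{stable}
Suppose that every non-zero quotient of $D$ has a tracial state.
If $y\in\Cu(D)$ and $\hat y>r>0$, then there are $p,k\in\N$
with $p/k>r$ and $p[1]\leq ky$.
\end{lemma}
\begin{proof}
Choose a fraction $p_0/k_0>r$ and a positive matrix $b$ over $D$
with $[b]\leq y$ and $d_\tau(b)>p_0/k_0$ for all $\tau$.
By hypothesis $b$ is full, so $[b]$ and $[1]$ are both order units
of the semigroup of classes of positive matrices.
Let $f$ be a state on this semigroup with $f([1])=1$.
Then $a\mapsto\sup_{\ep>0}f([(a-\ep)_+])$ is a normalized
lower semicontinuous dimension function, so it equals $d_\tau$
for some $\tau\in T(D)$ (\cite{BH,H14}).
Hence $f(p_0[1])<f(k_0[b])$.
Since this holds for every state, \cite[Proposition 2.1]{OPR} gives
$l\in\N$ with $(l+1)p_0[1]\leq lk_0[b]$. Take $p=lp_0$ and $k=lk_0$.
\end{proof}

\subsection{Cocycle actions and characters}

Let $\Gamma$ be a countable discrete group.
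A cocycle action $(\alpha,u):\Gamma\curvearrowright A$ consists of
$\alpha_g\in\Aut(A)$ and $u(g,h)\in U(A)$ with
$\alpha_1=\id$, $u(g,1)=u(1,g)=1$,
\[
\alpha_g\circ\alpha_h=\Ad u(g,h)\circ\alpha_{gh},\quad
u(g,h)u(gh,k)=\alpha_g(u(h,k))u(g,hk).
\]
It induces genuine actions on $A_\omega$, $\cM$, $T(A)$ and $\Cu(A)$.
It is outer if no $\alpha_g$ with $g\neq1$ is inner.
It is strongly outer if no such $\alpha_g$ becomes inner on
$\pi_\tau(A)''$ for an $\alpha_g$-invariant $\tau\in T(A)$.

\begin{definition}
We let $\nu(\alpha)\in\N\cup\{\infty\}$ be the least cardinality of
a finite $\Gamma$-orbit in the set of characters of $A_\omega$.
If there is no finite orbit, in particular if there is no character,
we put $\nu(\alpha)=\infty$.
\end{definition}

If $A$ is $\cZ$-stable, then $\rc(A)=0$ by \cite{R04}, and
$\nu(\alpha)=\infty$ because $\cZ$ embeds unitally in $A_\omega$ \cite{TW}.

\emph{Until the end of Section 4, $\Gamma$ is amenable and
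$B=A\rtimes_{(\alpha,u)}\Gamma$.}
The algebra $B$ is nuclear and is generated by $A$ and unitaries $\lambda_g$
implementing $\alpha_g$, with $\lambda_g\lambda_h=u(g,h)\lambda_{gh}$
(\cite{PR}).
It is simple when $(\alpha,u)$ is outer, by \cite{K81} and
the stabilization trick of \cite{PR}.

\begin{lemma}\label{QTS}
Every non-zero quotient of $B$ has a tracial state.
\end{lemma}
\begin{proof}
Such a quotient $D$ contains $A$ unitally.
Traces on a nuclear algebra are amenable \cite[Chapter 6]{BO},
so the compact convex set of states $\psi$ on $D$ with
$\psi(ax)=\psi(xa)$ for $a\in A$, $x\in D$ is not empty.
The maps $\Ad\lambda_g$ define an affine action of $\Gamma$ on this set.
A fixed point is a tracial state.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant central sequences}

The goal of this section is Theorem \ref{McDuff}.
Its main ingredient, Proposition \ref{Gamma}, is a form of
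the equivariant uniform property Gamma of \cite{SW25}.
That property was established in \cite{O1} for actions on $\cZ$-stable algebras,
and in \cite{O2,EHSSTW} for the trivial group and
algebras with strict comparison.
As in \cite{C76} and \cite{O1}, square roots will turn
almost invariance in $L^1$ into almost invariance in $L^2$.

In what follows, $\Theta$ always stands for a finite subset of
$\{\alpha_g\mid g\in\Gamma\}\cup\{\Ad v\mid v\in U(A)\}$.
We start from U. Haagerup's approximate diagonal,
in the symmetric form due to N. Ozawa.
Here $\lVert\cdot\rVert_\wedge$ is the projective tensor norm.

\begin{theorem}[{\cite[Theorem 3.1]{H83}, \cite{Oz}}]\label{diagonal}
Let $D$ be a unital nuclear $C^*$-algebra all of whose non-zero quotients have
tracial states. For a finite set $F\subset U(D)$ and $\delta>0$,
there are finitely many $w_i\in D$ such that
$\sum_i\lVert w_i\rVert^2\leq1$, $\sum_iw_i^*w_i\geq1/2$ and
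\[
\Bigl\lVert\sum_ivw_i\otimes w_i^*v^*-\sum_iw_i\otimes w_i^*\Bigr\rVert_\wedge
<\delta\quad\forall v\in F.
\]
\end{theorem}

\begin{lemma}\label{average}
For any $\Theta$ and $\eta>0$ there are $v_1,\dots,v_m\in A$ with
$\sum_i\lVert v_i\rVert^2\leq1$ and $\beta_1,\dots,\beta_m\in\Aut(A)$ such that
$\Phi(x)=\sum_iv_i\beta_i(x)v_i^*$ satisfies
\[
\lVert\theta(\Phi(x))-\Phi(x)\rVert_1\leq\eta\lVert x\rVert_1
\quad\text{and}\quad
\inf_{\tau\in T_\omega}\tau(\Phi(x))\geq\frac12\inf_{\tau\in T_\omega}\tau(x)
\]
for all $\theta\in\Theta$ and $x\in\cN_+$.
\end{lemma}
\begin{proof}
Write $\Theta=\{\alpha_h\mid h\in G\}\cup\{\Ad v\mid v\in V\}$
with $G$ and $V$ finite.
Choose a finite set $K\subset\Gamma$ with
$\lvert hK\triangle K\rvert<\eta\lvert K\rvert/2$ for $h\in G$.
Apply Theorem \ref{diagonal} with $\delta=\eta/2$ to the unitaries
$\alpha_g^{-1}(v)$ and $\alpha_{hg}^{-1}(u(h,g))$,
where $g\in K$, $h\in G$, $v\in V$. Put
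\[
\Phi_0(x)=\sum_iw_ixw_i^*,\quad
\Phi=\frac1{\lvert K\rvert}\sum_{g\in K}\alpha_g\circ\Phi_0.
\]
Since $\lVert axb\rVert_1\leq\lVert a\rVert\lVert x\rVert_1\lVert b\rVert$,
the map $\Phi_0$ is contractive for $\lVert\cdot\rVert_1$, and conjugation
by any of the chosen unitaries moves $\Phi_0(x)$ by at most
$\delta\lVert x\rVert_1$.
The first inequality now follows from
\[
\Ad v\circ\alpha_g=\alpha_g\circ\Ad\alpha_g^{-1}(v),\quad
\alpha_h\circ\alpha_g=\alpha_{hg}\circ\Ad\alpha_{hg}^{-1}(u(h,g)).
\]
The second follows from $\tau(\Phi_0(x))=\tau(x\sum_iw_i^*w_i)$.
\end{proof}

The next lemma and its proof are a slight variation on
H. Thiel's \cite[Lemmas 2.1, 2.2]{Th}.

\begin{lemma}\label{rank}
For $a\in A_+$ and $\delta>0$ there is a positive contraction $b$
in a matrix algebra over $A$ such that
$\tau(b)=\tau(a)$ and $d_\tau(b)\leq\tau(a)+\delta$ for all $\tau\in T(A)$.
\end{lemma}
\begin{proof}
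Take a non-zero $e\in A_+$ with $d_\tau(e)\leq\delta$ for all $\tau$,
and write $1=\sum_iy_i^*ey_i$.
Then $c=\sum_ie^{1/2}y_iay_i^*e^{1/2}$ satisfies
$\tau(c)=\tau(a)$ and $d_\tau(c)\leq\delta$.
Let $f_j(t)=\min\{(t-j)_+,1\}$ and $b=\bigoplus_{j\geq0}f_j(c)$,
which is a finite sum.
For $t>0$ we have $\sum_jf_j(t)=t$, and at most $t+1$ terms are non-zero.
Hence $\tau(b)=\tau(c)$ and $d_\tau(b)\leq\tau(c)+d_\tau(c)$.
\end{proof}

\begin{lemma}\label{place}
Suppose $\rc(A)<1/4$. Let $M\in\N$ and let $b\in A$ be a positive contraction
with $d_\tau(b)\leq1/(4M)$ for all $\tau\in T(A)$.
Let $Z$ be a set of at most $M$ elements of
$\bigcup_{\gamma\in\Aut(A)}\cN\gamma(b^{1/4})$.
Then there is $x\in\cN b^{1/4}$ with $x^*x=b$ and $x^*z=0$ for all $z\in Z$.
\end{lemma}
\begin{proof}
Represent each $z\in Z$ by a bounded sequence $(z_n)_n$ in
$A\gamma(b^{1/4})$, with $\gamma$ depending on $z$,
and put $c_n=\sum_{z}z_nz_n^*$.
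Then $d_\tau(c_n)\leq1/4$, and so $d_\tau((1/n-c_n)_+)\geq3/4$,
for all $\tau\in T(A)$. Therefore $b\precsim(1/n-c_n)_+$.
Choose $x_n\in A$ with $x_n^*x_n=(b-1/n)_+$ and
$x_nx_n^*\in\Her((1/n-c_n)_+)$.
Then $\lVert x_n^*c_nx_n\rVert\leq1/n$.
So $x=(x_n)_n$ satisfies $x^*x=b$ and $x^*z=0$.
In any $C^*$-algebra, $x$ is a left multiple of $(x^*x)^{1/4}$.
\end{proof}

It is essential that the constant $L$ in the following lemma
depends on $Y$ only through its cardinality.

\begin{lemma}\label{increment}
Suppose $\rc(A)<1/4$. For any $\Theta$, $\ep>0$ and $k\in\N$
there is $L>0$ with the following property.
If $Y\subset\cN$ contains $1$ and $\lvert Y\rvert\leq k$,
then there is a self-adjoint $d\in\cN$ with $\lVert d\rVert\leq L$
such that, for all $\tau\in T_\omega$,
\begin{enumerate}
\item $\tau(dy)=0$ for every $y\in Y$,
\item $\tau(d^2)\geq1$, and $\tau(d^2y)\leq256\,\tau(y)$
for every positive $y\in Y$,
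\item $\lVert\theta(d)-d\rVert_2\leq\ep$ for every $\theta\in\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\Phi$, $m$, $v_i$, $\beta_i$ from Lemma \ref{average}
with $\eta=\ep^2/32$, and set
\[
R=64m^2,\quad k'=4k+4\lvert\Theta\rvert,\quad N=m^2k',\quad t=\frac1{16NR}.
\]
Lemma \ref{rank} gives a positive contraction $b_0$ with
$\tau(b_0)=3t/2$ and $d_\tau(b_0)\leq2t$ on $T(A)$.
As $b_0\precsim1$, we can write $(b_0-1/4)_+=v^*v$ with $b=vv^*\in A$. Then
\[
t\leq\tau(b)\leq d_\tau(b)\leq2t\quad\forall\tau\in T(A).
\]

For $j=1,\dots,N$ we shall construct $x_{j,1},\dots,x_{j,R}\in\cN b^{1/4}$
and a self-adjoint contraction $e_j\in\cN$.
Write $d_j=e_1+\dots+e_j$ and $d_0=0$.
At stage $j$, let $Y_j$ consist of the elements
\[
y,\quad d_{j-1}y+yd_{j-1},\quad \theta(d_{j-1})-d_{j-1},\quad
d_{j-1}-\theta^{-1}(d_{j-1})\qquad(y\in Y,\ \theta\in\Theta)
\]
and their adjoints. Thus $\lvert Y_j\rvert\leq k'$.
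Choose $x_l=x_{j,l}$ for $l=1,\dots,R$ in turn, so that $x_l^*x_l=b$,
so that $x_l^*x_{j',l'}=0$ for every $x_{j',l'}$ chosen earlier, and so that
\begin{equation}\label{decouple}
(v_i\beta_i(x_l))^*\,y\,v_{i'}\beta_{i'}(x_{l'})=0
\quad\text{for all }i,i',\ y\in Y_j\text{ and }l'<l.
\end{equation}
After applying $\beta_i^{-1}$ to \eqref{decouple}, these are at most
$NR+Rm^2k'=2NR$ conditions of the kind allowed in Lemma \ref{place}.
Since $2t=1/(8NR)$, the choice is possible.
Taking adjoints shows that \eqref{decouple} holds for all $l'\neq l$.

Let $\zeta=\exp(2\pi\sqrt{-1}/R)$. For $s=0,\dots,R-1$ put
\[
\xi_s=\frac1{\sqrt R}\sum_{l=1}^R\zeta^{sl}x_l,\quad
h_s=\Phi(\xi_s\xi_s^*)^{1/2}.
\]
Note that $\xi_s^*\xi_s=b$, so $0\leq h_s\leq1$. Define
\[
h=\frac1R\sum_sh_s,\quad e_j=h_0-h,\quad
q_j=\frac1R\sum_s\xi_s\xi_s^*=\frac1R\sum_lx_lx_l^*.
\]
All the $x_{j,l}$ have mutually orthogonal ranges, so $\sum_jq_j\leq1/R$.

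To estimate $e_j$, fix $\tau\in T_\omega$ and
extend it to a normal trace on $\cN^{**}$.
Let $P_l\in\cN^{**}$ be the support projection of $\Phi(x_lx_l^*)$.
By \eqref{decouple}, $P_lyP_{l'}=0$ for $y\in Y_j$ and $l\neq l'$.
In particular the $P_l$ are orthogonal.
The element $U=\sum_l\zeta^lP_l+(1-\sum_lP_l)$ is a unitary with
$U^sv_i\beta_i(\xi_0)=v_i\beta_i(\xi_s)$, whence $h_s=U^sh_0U^{-s}$.
As $h_0$ is supported under $\sum_lP_l$, averaging over $s$ gives
\[
h=\sum_lP_lh_0P_l,\quad e_j=\sum_{l\neq l'}P_lh_0P_{l'},\quad
\Phi(q_j)=\sum_lP_lh_0^2P_l\geq h^2.
\]
Consequently
\begin{equation}\label{e1}
\tau(e_jy)=0\quad\forall y\in Y_j.
\end{equation}
For positive $y\in Y$ we also get $\tau(h_0^2y)=\tau(\Phi(q_j)y)$.
Since $e_j^2\leq2h_0^2+2h^2$, this yields
\begin{equation}\label{e2}
\tau(e_j^2y)\leq4\tau(\Phi(q_j)y).
\end{equation}
Next, $h_0^2$ is a sum of $m$ positive elements on each of which
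$d_\tau$ is at most $2t$. So $\tau(h)=\tau(h_0)\leq2mt$.
Moreover $\lVert h\rVert^2\leq\lVert\Phi(q_j)\rVert\leq1/R$.
Hence $\tau(h^2)\leq t/4$, and
\begin{equation}\label{e3}
\tau(e_j^2)=\tau(h_0^2)-\tau(h^2)\geq t/2-t/4=t/4.
\end{equation}
Finally, the Powers-St\o rmer inequality gives
$\lVert\theta(h_s)-h_s\rVert_2^2\leq\lVert\theta(h_s^2)-h_s^2\rVert_1
\leq2\eta t$ for $\theta\in\Theta$. Thus
\begin{equation}\label{e4}
\lVert\theta(e_j)-e_j\rVert_2^2\leq8\eta t.
\end{equation}

We now add up. By \eqref{e1}, for $y\in Y$ we have $\tau(d_Ny)=0$ and
$\tau(d_j^2y)=\tau(d_{j-1}^2y)+\tau(e_j^2y)$.
So \eqref{e2} and \eqref{e3} give
$\tau(d_N^2y)\leq4\tau(y)/R$ for positive $y\in Y$, and
$\tau(d_N^2)\geq Nt/4=1/(64R)$.
For any $x,e\in\cN$,
\begin{equation}\label{cross}
\tau\bigl((\theta(x)-x)(\theta(e)-e)\bigr)
=(\tau\circ\theta)\bigl((x-\theta^{-1}(x))e\bigr)
-\tau\bigl((\theta(x)-x)e\bigr).
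\end{equation}
This vanishes for $x=d_{j-1}$ and $e=e_j$,
because \eqref{e1} holds for all limit traces.
Therefore \eqref{e4} gives
$\lVert\theta(d_N)-d_N\rVert_2^2\leq8\eta tN=\eta/(2R)$.
The element $d=8\sqrt R\,d_N$ has the required properties,
with $L=8\sqrt R\,N$.
\end{proof}

Put $C=7\cdot256^2$.

\begin{lemma}\label{noise}
Suppose $\rc(A)<1/4$. Let $T\geq C$, and let $F$ be a finite set of
contractions in $A$ containing $1$.
For any $\Theta$ and $\ep>0$ there is a self-adjoint $z\in A$ such that
\[
\lVert z\rVert\leq T,\quad \tau(z^2)\geq1/2,\quad
\lvert\tau(za)\rvert\leq2C/T^3,\quad \lVert\theta(z)-z\rVert_2\leq2\ep
\]
for all $\tau\in T(A)$, $a\in F$ and $\theta\in\Theta$.
\end{lemma}
\begin{proof}
Take $L$ from Lemma \ref{increment} for
$k=\lvert F\rvert+3+2\lvert\Theta\rvert$, and let $M\in\N$ be large.
Starting with $s_0=0$, define $s_1,\dots,s_M\in\cN$ as follows.
Given $s=s_{j-1}$, apply that lemma to
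\[
Y=F\cup\{s,s^2,s^3\}\cup
\{\theta(s)-s,\ s-\theta^{-1}(s)\mid\theta\in\Theta\}
\]
to get $d$, and let $s_j=s+M^{-1/2}d$.
By induction and \eqref{cross}, for $\tau\in T_\omega$ and $a\in F$,
\[
\tau(s_ja)=0,\quad j/M\leq\tau(s_j^2)\leq256j/M,\quad
\lVert\theta(s_j)-s_j\rVert_2^2\leq\ep^2j/M.
\]
Expand $\tau(s_j^4)$, using $\tau(s^3d)=0$,
$\tau(sdsd)\leq\tau(s^2d^2)\leq256^2$ and $\lvert\tau(sd^3)\rvert\leq16L^3$.
We obtain
\[
\tau(s_j^4)\leq\tau(s_{j-1}^4)+6\cdot256^2M^{-1}+64L^3M^{-3/2}+L^4M^{-2}.
\]
As $L$ is independent of $M$, we can arrange $\tau(s_M^4)\leq C$
for all $\tau\in T_\omega$.

Let $f(x)=\max\{-T,\min\{x,T\}\}$. Then
$\lvert x-f(x)\rvert\leq x^4/T^3$ and $x^2-f(x)^2\leq x^4/T^2$. Hence
\[
\lvert\tau(f(s_M)a)\rvert\leq C/T^3\quad\text{and}\quad
\tau(f(s_M)^2)\geq1-C/T^2>1/2.
\]
A $1$-Lipschitz function does not increase the tracial $2$-distance
between self-adjoint elements, so
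$\lVert\theta(f(s_M))-f(s_M)\rVert_2\leq\ep$.
Represent $f(s_M)$ by self-adjoint elements $z_n\in A$ of norm at most $T$.
Then $z=z_n$ works for $\omega$-almost all $n$.
\end{proof}

\begin{proposition}\label{Gamma}
If $\rc(A)<\infty$, there is a projection $p\in\cM^\alpha$ such that
$\tau(pa)=\tau(a)/2$ for all $a\in A$ and $\tau\in T_\omega$.
\end{proposition}
\begin{proof}
Replacing $A$ by $M_N(A)$ and amplifying the action does not change
$\cM^\alpha$. So we may assume $\rc(A)<1/4$.
Call a positive contraction $y\in\cM^\alpha$ $(c,\kappa)$-good if
\[
\tau(y-y^2)\leq c\quad\text{and}\quad
\lvert\tau(ya)-\tau(a)/2\rvert\leq\kappa\lVert a\rVert
\quad\forall\tau\in T_\omega,\ a\in A.
\]
The scalar $1/2$ is $(1/4,0)$-good.
Let $T\geq C$ and let $y$ be $(c,\kappa)$-good with $c\leq1/4$.
We claim that there is a $(c',\kappa')$-good element, where
\[
c'=c-\frac{c^2}{2T^2}+\frac C{T^4},\quad \kappa'=\kappa+\frac C{T^4}.
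\]

Given $F$, $\Theta$ and $\ep$, take $z\in A$ from Lemma \ref{noise}.
Put $w=y-y^2$ and $y'=y+T^{-1}wz\in\cN$.
Since $y$ commutes with $z$, we have $0\leq y-w\leq y'\leq y+w\leq1$ and
\[
y'-y'^2=w+T^{-1}(1-2y)wz-T^{-2}w^2z^2.
\]
For $f\in\cM_+$ and $\tau\in T_\omega$, the functional $a\mapsto\tau(fa)$
on $A$ is $\tau(f)$ times a tracial state.
Apply this to $w$, to $w^2$, and to the positive and negative parts of
$(1-2y)w$. As $0\leq w\leq1/4$, we get
\[
\lvert\tau((y'-y)a)\rvert\leq\frac C{T^4}\quad(a\in F),\qquad
\tau(y'-y'^2)\leq\tau(w)+\frac C{T^4}-\frac{\tau(w)^2}{2T^2}\leq c'.
\]
Also $\lVert\theta(y')-y'\rVert_2\leq2\ep$ for $\theta\in\Theta$.
A diagonal argument over $F$, $\Theta$ and $\ep$ proves the claim.

Now let $0<\delta<1/4$ and take an integer $T\geq C/\delta^2$.
As long as $c\geq\delta$, the claim lowers $c$ by at least $\delta^2/(4T^2)$.
Starting from $(1/4,0)$, we reach $c<\delta$ in at most $T^3$ steps,
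and then $\kappa\leq C/T\leq\delta$.
Another diagonal argument gives a $(0,0)$-good element, which is $p$.
\end{proof}

To pass from projections to matrix units, we glue solutions found
at individual traces, in the spirit of \cite{CETWW,SW25}.
These solutions come from the following extension of Ocneanu's theorem,
due to G. Szab\'o and L. Wouters.
Let $\mathcal R$ denote the hyperfinite II$_1$-factor.

\begin{theorem}[\cite{SW24}]\label{SW}
Let $M$ be a von Neumann algebra with separable predual such that
$M\cong M\bar\otimes\mathcal R$. Every action $\beta$ of a countable discrete
amenable group on $M$ is cocycle conjugate to $\beta\otimes\id_{\mathcal R}$.
\end{theorem}

\begin{theorem}\label{McDuff}
Suppose $\rc(A)<\infty$. For every $k\in\N$ there is a completely positive
contractive order zero map $\phi:M_k\to(A_\omega)^\alpha$ such that
$\rho\circ\phi$ is a unital homomorphism.
\end{theorem}
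\begin{proof}
Fix $\Theta$. For a family $x=(x_{ij})_{i,j=1}^k$ of contractions put
\begin{align*}
\Delta(x)={}&\sum_{i,j,l,m}\lvert x_{ij}x_{lm}-\delta_{jl}x_{im}\rvert^2
+\sum_{i,j}\lvert x_{ij}^*-x_{ji}\rvert^2\\
&+\Bigl\lvert1-\sum_ix_{ii}\Bigr\rvert^2
+\sum_{\theta\in\Theta}\sum_{i,j}\lvert\theta(x_{ij})-x_{ij}\rvert^2.
\end{align*}

We first show that $\inf_x\tau(\Delta(x))=0$ for each $\tau\in T(A)$,
where $x$ runs over families in $A$.
Let $\sigma$ be a countable convex combination of the traces
$\tau\circ\alpha_g$ in which all coefficients are positive.
The cocycle action extends to $M=\pi_\sigma(A)''$.
This algebra is injective and of type II$_1$,
so $M\cong M\bar\otimes\mathcal R$ by \cite{C76}.
By the stabilization trick \cite{PR}, there is a genuine action $\beta$ on
$M\bar\otimes B(\ell^2\Gamma)$ such that each $\beta_g$ is an inner
perturbation of $\alpha_g\otimes\id$.
Theorem \ref{SW} gives a $\beta$-fixed unital copy of $M_k$ in the asymptotic
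centralizer of $M\bar\otimes B(\ell^2\Gamma)$.
Inner automorphisms act trivially on this centralizer,
and it is canonically that of $M$ (see \cite[Section II]{C74}).
By Kaplansky's density theorem, $\inf_x\sigma(\Delta(x))=0$.
This suffices, as $\tau$ is dominated by a multiple of $\sigma$.

Let $\mathcal C$ be the set of $f\in\Aff(T(A))$ for which some family $x$ in $A$
satisfies $\tau(\Delta(x))<f(\tau)$ for all $\tau$.
It is open and closed upwards.
For families $x,x'$ in $A$ and $p$ as in Proposition \ref{Gamma},
\[
\tau\bigl(\Delta(px+(1-p)x')\bigr)
=\tau\bigl(p\Delta(x)+(1-p)\Delta(x')\bigr)
=\tfrac12\tau\bigl(\Delta(x)+\Delta(x')\bigr)
\]
for all $\tau\in T_\omega$.
Passing to representing sequences, we see that $\mathcal C$ is closed under
midpoints. Being open, it is convex.
Suppose that a constant $\ep>0$ is not in $\mathcal C$.
A functional separating it from $\mathcal C$ is positive,
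so there is $\tau\in T(A)$ with $f(\tau)\geq\ep$ for all $f\in\mathcal C$.
This contradicts the preceding paragraph.
Hence $\inf_x\max_\tau\tau(\Delta(x))=0$ for every $\Theta$,
and a diagonal argument gives a unital homomorphism $M_k\to\cM^\alpha$.

The cone over $M_k$ is projective \cite{Lo}, so it remains to check that
$\rho$ maps $(A_\omega)^\alpha$ onto $\cM^\alpha$.
This is the usual $\sigma$-ideal argument (cf.\ \cite{KR14,Sz}).
Let $x\in A^\omega$ with $\rho(x)\in\cM^\alpha$, and let $E$ be
the $C^*$-algebra generated by $A$ and all $\alpha_g(x)$.
An approximate unit of $E\cap J$ is an approximate unit of the ideal
it generates in $C^*(E,\lambda_g\mid g\in\Gamma)\subset B^\omega$,
so suitable convex combinations of it are quasicentral in that algebra.
A diagonal argument gives a positive contraction $e\in J$ which commutes with
$E$ and all $\lambda_g$, and acts as a unit on $E\cap J$.
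Then $(1-e)x$ lies in $(A_\omega)^\alpha$ and has the same image as $x$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison and $\cZ$-stability of crossed products}

We assume $\rc(A)<\infty$ in this whole section.
An element of $\Cu(A)$ and its image in $\Cu(B)$ are denoted by the same letter,
but for $x\in\Cu(A)$ the function $\hat x$ is always taken on all of $T(A)$.
The natural map $\Cu(B)\to\Cu(B^\omega)$ is an order embedding.

Commuting unital subalgebras $D_1,D_2\subset B^\omega$ give a homomorphism
$D_1\otimes_{\max}D_2\to B^\omega$.
For $[a]\in\Cu(D_1)$ and $[f]\in\Cu(D_2)$ we write
$[a]\cdot[f]\in\Cu(B^\omega)$ for the class of the image of $a\otimes f$.
This product is additive and order preserving in each variable,
and $[a]\cdot[1]=[a]$.

\subsection{Reduction to the coefficient algebra}

\begin{lemma}\label{lower}
Let $s\in\Cu(B)$ be full and let $r>0$.
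Suppose that $s\leq z$ for every $z\in\Cu(B)$ with $\hat z>r$.
Then $B$ has $r$-comparison.
\end{lemma}
\begin{proof}
We claim that $\hat x+r<\hat y$ and $x\leq y+s$ together imply $x\leq y$.
Let $x''\ll x'\ll x$. By (O6) there is $e\leq x,y$ with $x'\leq e+s$.
Choose $e'\ll e$ with $x''\leq e'+s$.
By (O5) there is $z$ with $e'+z\leq y\leq e+z$.
Then $\hat x+r<\hat y\leq\hat x+\hat z$, so $\hat z>r$ and $s\leq z$.
Thus $x''\leq e'+z\leq y$, and the claim follows.

Now let $\hat x+r<\hat y$ and $x'\ll x$.
Since $s$ is full, $x'\leq y+ks$ for some $k\in\N$.
Applying the claim $k$ times gives $x'\leq y$. Hence $x\leq y$.
\end{proof}

\begin{lemma}\label{divide}
Let $x'_j\ll x_j$ in $\Cu(A)$ for $j=1,\dots,m$.
Let $y\in\Cu(B)$ and $k\in\N$ satisfy $\sum_jx_j\leq ky$ in $\Cu(B)$.
For any $\delta>0$ there are $z_j\in\Cu(A)$ such that
$\sum_jz_j\leq y$ in $\Cu(B)$ and $\hat z_j\geq\hat x'_j/k-\delta$.
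\end{lemma}
\begin{proof}
Choose $\ep>0$ and positive matrices $a_j$ over $A$ with
$x'_j\leq[(a_j-2\ep)_+]$ and $[a_j]\ll x_j$.
Then choose a positive matrix $b$ over $B$ with $[b]\leq y$ and
$\sum_j[a_j]\leq k[b]$.
Let $\phi$ be as in Theorem \ref{McDuff}, and represent $f=\phi(e_{11})$
by positive contractions $f_n\in A$.
Since $(A_\omega)^\alpha\subset B_\omega$, we have
$k[f]\leq[1]$ in $\Cu(B_\omega)$. Therefore
\[
\sum_j[a_j]\cdot[f]\leq[b]\cdot k[f]\leq[b]\quad\text{in }\Cu(B^\omega).
\]
Put $a_{j,n}=f_n^{1/2}a_jf_n^{1/2}$, with $f_n$ acting diagonally.
It follows that $\bigoplus_j(a_{j,n}-\ep)_+\precsim b$ over $B$
for $\omega$-almost all $n$.

Let $g:[0,\infty)\to[0,1]$ be continuous, zero on $[0,\ep]$
and one on $[2\ep,\infty)$.
The element $\rho(f)$ is a minimal projection of
a unital copy of $M_k$ commuting with $A$. Hence
\[
\lim_{n\to\omega}\max_{\tau\in T(A)}
\lvert\tau(g(a_{j,n}))-\tau(g(a_j))/k\rvert=0.
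\]
Since $d_\tau((a_{j,n}-\ep)_+)\geq\tau(g(a_{j,n}))$ and
$\tau(g(a_j))\geq\hat x'_j(\tau)$,
we may take $z_j=[(a_{j,n}-\ep)_+]$ for a suitable $n$.
\end{proof}

\begin{proposition}\label{reduce}
Let $r>0$. Suppose that there is a non-zero $s\in\Cu(A)$ such that
$s\leq x$ in $\Cu(B)$ for every $x\in\Cu(A)$ with $\hat x>r$.
Then $\rc(B)\leq r$.
\end{proposition}
\begin{proof}
Let $y\in\Cu(B)$ with $\hat y>r$.
By Lemmas \ref{stable} and \ref{QTS}, $p[1]\leq ky$ for some $p/k>r$.
Lemma \ref{divide}, with $x'_1=x_1=p[1]$, gives $x\in\Cu(A)$
with $\hat x>r$ and $x\leq y$. So $s\leq y$.
As $A$ is simple and contains the unit of $B$, the class $s$ is full in $\Cu(B)$,
and Lemma \ref{lower} applies.
\end{proof}

\subsection{Orbits of characters}

Put $P=B^\omega\cap A'$.
The automorphisms $\Ad\lambda_g$ define an action of $\Gamma$ on $P$.
It extends the action on $A_\omega$, and we call it $\alpha$ as well.
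For $x\in\Cu(A)$ and $y\in\Cu(P)$, conjugation by $\lambda_g$ shows
\begin{equation}\label{move}
\alpha_g^{-1}(x)\cdot y=x\cdot\alpha_g(y)\quad\text{in }\Cu(B^\omega).
\end{equation}

\begin{definition}
Let $n\in\N$. We call $f\in P_+$ $n$-movable if there are
$g_1,\dots,g_n\in\Gamma$, not necessarily distinct, such that
$\sum_j[\alpha_{g_j}(f)]\leq[1]$ in $\Cu(P)$.
We call $h\in P_+$ negligible if $h\precsim a$ in $B^\omega$
for every non-zero $a\in A_+$.
\end{definition}

Notice that the number $m$ in the next proposition does not enter the bound.

\begin{proposition}\label{cover}
Suppose that $[1]\leq[f_1]+\dots+[f_m]+[h]$ in $\Cu(P)$,
where each $f_i$ is $n$-movable and $h$ is negligible.
Then $\rc(B)\leq\rc(A)/n$.
\end{proposition}
\begin{proof}
Let $g_{i1},\dots,g_{in}$ witness that $f_i$ is $n$-movable, and write
$\alpha_{ij}=\alpha_{g_{ij}}$.
Fix $r>\rc(A)/n$, and choose $\delta>0$ with
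\[
n(r-mn\delta)>\rc(A)+2\delta.
\]
Take $b\in A_+$ and $\ep>0$ such that $d_\tau(b)\leq\delta$ on $T(A)$ and
$s=[(b-2\ep)_+]$ is non-zero.
We verify the hypothesis of Proposition \ref{reduce} for $s$ and $r$.

Let $x\in\Cu(A)$ with $\hat x>r$, and put $y_0=x$.
We construct $x_i,y_i\in\Cu(A)$ for $i=1,\dots,m$ such that, in $\Cu(A)$,
\[
x_i+y_i\leq y_{i-1},\quad \hat y_i>r-in\delta,\quad
s\leq\sum_{j=1}^n\alpha_{ij}^{-1}(x_i).
\]
Suppose $y_{i-1}=[c]$ is given.
By the choice of $\delta$, we have $b\precsim\bigoplus_j\alpha_{ij}^{-1}(c)$.
Hence $(b-\ep)_+=\sum_jv_j^*v_j$ for some $v_j\in A\otimes\mathcal K$ with
$v_jv_j^*\in\Her(\alpha_{ij}^{-1}(c))$.
Put $c'=\sum_j\alpha_{ij}(v_jv_j^*)\in\Her(c)$.
Since $v_j^*v_j\leq b$, we have $d_\tau(c')\leq n\delta$ on $T(A)$. Moreover
\[
s\ll[(b-\ep)_+]\leq\sum_j[v_jv_j^*]\leq\sum_j\alpha_{ij}^{-1}([c']).
\]
Choose $x_i\ll[c']$ with $s\leq\sum_j\alpha_{ij}^{-1}(x_i)$.
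By (O5) there is $y_i$ with $x_i+y_i\leq y_{i-1}\leq[c']+y_i$.
Then $\hat y_i>r-in\delta$, which finishes the construction.

By \eqref{move},
\[
s\cdot[f_i]\leq\sum_j\alpha_{ij}^{-1}(x_i)\cdot[f_i]
=x_i\cdot\sum_j[\alpha_{ij}(f_i)]\leq x_i.
\]
The class $y_m$ is non-zero, so it dominates a non-zero element of $A_+$.
As $s\leq[1]$, we get $s\cdot[h]\leq[h]\leq y_m$. Altogether,
\[
s=s\cdot[1]\leq x_1+\dots+x_m+y_m\leq x
\]
in $\Cu(B^\omega)$, and hence in $\Cu(B)$.
\end{proof}

\begin{lemma}\label{dichotomy}
Let $Q\subset P$ be a unital $\Gamma$-invariant $C^*$-subalgebra and let
$n\in\N$. At least one of the following holds.
\begin{enumerate}
\item There are $n$-movable $f_1,\dots,f_m$ with $[1]\leq\sum_i[f_i]$ in $\Cu(P)$.
\item There is a proper closed $\Gamma$-invariant ideal $I\subset Q$ such that
$Q/I\cong M_{k_1}\oplus\dots\oplus M_{k_l}$ with $k_1+\dots+k_l<n$.
\end{enumerate}
\end{lemma}
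\begin{proof}
If (1) fails, the $n$-movable elements of $Q$ generate a proper invariant ideal.
Enlarge it to a maximal proper invariant ideal $I$.
Suppose that $Q/I$ contains $n$ non-zero orthogonal positive elements,
and lift them to orthogonal positive elements $d_1,\dots,d_n\in Q$.
The translates of any non-zero element of $Q/I$ generate $Q/I$ as an ideal.
So we can successively choose $g_j\in\Gamma$ and $x_j\in Q$ such that
\[
w=\alpha_{g_1}^{-1}(d_1)\,x_1\,\alpha_{g_2}^{-1}(d_2)\,x_2\cdots
x_{n-1}\,\alpha_{g_n}^{-1}(d_n)\notin I.
\]
Then $\alpha_{g_j}(w^*w)\precsim d_j$ for each $j$, so $w^*w$ is $n$-movable.
This contradicts $w\notin I$.
Thus every abelian subalgebra of $Q/I$ has dimension less than $n$,
which gives (2).
\end{proof}

The following is an equivariant form of an observation in \cite{KR15}.

\begin{lemma}\label{character}
If alternative {\rm(2)} of Lemma \ref{dichotomy} holds for $Q=A_\omega$,
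then $\nu(\alpha)<n$.
\end{lemma}
\begin{proof}
Let $\pi:A_\omega\to A_\omega/I$ be the quotient map, and let
$D\subset A_\omega$ be a separable unital invariant subalgebra.
Since $\Gamma$ is countable, repeated reindexing of central sequences gives
equivariant unital homomorphisms $\iota_1,\iota_2,\ldots:D\to A_\omega$
with commuting ranges.
Whenever $\pi(\iota_l(D))$ is non-abelian, pick $a_l,b_l$ in it
with $a_lb_l\neq b_la_l$.
Taking commutators with the $b_l$ shows that the $a_l$ are linearly independent.
So $\pi(\iota_l(D))$ is abelian for some $l$.
This algebra is invariant and has dimension less than $n$.
Hence $D$ has a character $\chi_D$ whose orbit has fewer than $n$ points.

Extend each $\chi_D$ to a state on $A_\omega$.
Let $\chi$ be the limit of these states along a cofinal ultrafilter
on the directed set of all such $D$. Then $\chi$ is a character.
Given $g_1,\dots,g_n\in\Gamma$, there are $i\neq j$ such that
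$\chi_D\circ\alpha_{g_i}=\chi_D\circ\alpha_{g_j}$ on $D$ for almost all $D$.
Thus $\chi\circ\alpha_{g_i}=\chi\circ\alpha_{g_j}$,
and the orbit of $\chi$ has fewer than $n$ points.
\end{proof}

\subsection{$\cZ$-stability of crossed products}

We can now prove the main results.
The quotient of a finite number by $\infty$ is understood to be zero.

\begin{theorem}\label{main}
Let $A$ be a unital, simple, separable, nuclear, stably finite,
infinite dimensional $C^*$-algebra with $\rc(A)<\infty$.
For any cocycle action $(\alpha,u)$ on $A$ of a countable discrete
amenable group $\Gamma$,
\[
\rc(A\rtimes_{(\alpha,u)}\Gamma)\leq\rc(A)/\nu(\alpha).
\]
In particular $\rc(A\rtimes_{(\alpha,u)}\Gamma)\leq\rc(A)$.
\end{theorem}
\begin{proof}
Let $n\in\N$ with $n\leq\nu(\alpha)$.
By Lemma \ref{character}, alternative (1) of Lemma \ref{dichotomy} holds.
Apply Proposition \ref{cover} with $h=0$.
\end{proof}

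To obtain $\cZ$-stability we use a theorem of Matui and Sato \cite{MS12},
in the form recorded in \cite[Theorem 2.6]{TWW}.

\begin{theorem}\label{MS}
Let $D$ be a unital, simple, separable, nuclear $C^*$-algebra with
$T(D)\neq\emptyset$ and strict comparison.
Suppose that for each $k\geq2$ there is a completely positive contractive
order zero map $\phi:M_k\to D_\omega$ such that $\tau(\phi(1))=1$
for all limit traces $\tau$. Then $D$ is $\cZ$-stable.
\end{theorem}

\begin{theorem}\label{iff}
In the situation of Theorem \ref{main}, suppose that
$B=A\rtimes_{(\alpha,u)}\Gamma$ is simple.
Then the three conditions below are equivalent,
and they hold if $\nu(\alpha)=\infty$.
\begin{enumerate}
\item $B$ is $\cZ$-stable.
\item $B^\omega\cap A'$ has no non-zero finite dimensional representation.
\item $\rc(B)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
If (1) holds, $\cZ$ embeds unitally in $B_\omega\subset B^\omega\cap A'$,
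which gives (2).
If (2) holds, then Lemma \ref{dichotomy} with $Q=P$ and
Proposition \ref{cover} give $\rc(B)\leq\rc(A)/n$ for all $n$.
If (3) holds, $B$ has strict comparison.
The maps of Theorem \ref{McDuff} take values in $B_\omega$,
and limit traces of $B$ restrict to limit traces of $A$.
So Theorem \ref{MS} gives (1).
The last assertion follows from Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{outer>Z}
Let $A$ and $\Gamma$ be as in Theorem \ref{main}, and let $(\alpha,u)$ be
an outer cocycle action.
If $\Gamma$ has no finite orbit in the set of characters of $A_\omega$,
then $A\rtimes_{(\alpha,u)}\Gamma$ is $\cZ$-stable.
\end{corollary}
\begin{proof}
The crossed product is simple, so Theorem \ref{iff} applies.
\end{proof}

When $A$ is $\cZ$-stable, the hypotheses on $\rc(A)$ and on characters
are automatic. So the corollary contains the $\cZ$-stability of the
crossed products in \cite{MS14}.

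Here are two other situations to which the method applies.
Let $\Lambda\subset\Gamma$ be a subgroup of finite index.
Following \cite{SWZ}, we say that $\alpha$ has finite Rokhlin dimension
relative to $\Lambda$ if there are finitely many equivariant completely positive
order zero maps $\psi_l:C(\Gamma/\Lambda)\to A_\omega$ with $\sum_l\psi_l(1)=1$.
Their ranges need not commute.

\begin{corollary}\label{Rokhlin}
Let $A$, $\Gamma$ and $(\alpha,u)$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $\alpha$ has finite Rokhlin dimension relative to $\Lambda$, then
$\rc(B)\leq\rc(A)/[\Gamma:\Lambda]$.
If $\Gamma$ is infinite and residually finite and this hypothesis holds
for every $\Lambda$ of finite index, then $B$ is $\cZ$-stable.
\item If $\beta\in\Aut(A)$ has the tracial Rokhlin property
in the sense of \cite{OP}, then $A\rtimes_\beta\Z$ is $\cZ$-stable.
\end{enumerate}
\end{corollary}
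\begin{proof}
(1) The images of the minimal projections under the $\psi_l$ are
$[\Gamma:\Lambda]$-movable and sum to $1$, so Proposition \ref{cover} applies.
In the second case $\rc(B)=0$, and $\Gamma$ acts faithfully on $A_\omega$.
So the action is outer, and Theorem \ref{iff} applies.

(2) Since $A$ is simple and separable, there are non-zero $a_k\in A_+$
such that each non-zero $a\in A_+$ satisfies $a_k\precsim a$ for large $k$.
Take Rokhlin towers of a fixed height $n$, with tolerances tending to zero,
whose remainders are subequivalent to $a_k$.
They give orthogonal projections $e_1,\dots,e_n\in A_\omega$
with $\beta(e_j)=e_{j+1}$ for $j<n$ and with $1-\sum_je_j$ negligible.
Each $e_j$ is $n$-movable. As $n$ is arbitrary, we conclude as in (1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A remark on non-amenable groups}

For non-amenable groups with nuclear crossed product,
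no condition on characters is needed.
For $\cZ$-stable coefficient algebras, results of this kind
are found in \cite{GGKNV,G}.

\begin{theorem}\label{nonamenable}
Suppose $\rc(A)<\infty$. Let $(\alpha,u)$ be an outer cocycle action on $A$
of a countable discrete group $\Gamma$, and let $B$ be the reduced twisted
crossed product. If $A$ has no invariant tracial state,
then $B$ is simple and purely infinite.
In particular, if $\Gamma$ is not amenable and $B$ is nuclear,
then $B$ is $\cZ$-stable.
\end{theorem}
\begin{proof}
By the Hahn-Banach theorem, there are finitely many $g_j\in\Gamma$ and
self-adjoint $a_j\in A$ with $\sum_j\tau(\alpha_{g_j}(a_j)-a_j)>0$
for all $\tau\in T(A)$.
After adding scalars, rescaling and inserting a term with $g_j=1$,
we may assume $a_j\geq0$ and $\sum_ja_j=1$.
Lemma \ref{rank} and compactness then give $\kappa>0$ and $x'_j\ll x_j$
in $\Cu(A)$ with
\[
\sum_j\hat x_j(\tau)\leq1+\kappa\quad\text{and}\quad
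\sum_j\hat x'_j(\tau\circ\alpha_{g_j})>(1+\kappa)^3\quad\forall\tau\in T(A).
\]

Let $y\in\Cu(A)$ with $\hat y\geq r>0$. Choose $p,k\in\N$ such that
$p/k>r(1+\kappa)^{-2}$ and $kr-p(1+\kappa)>\rc(A)$.
Then $\sum_jpx_j\leq ky$ in $\Cu(A)$.
Lemma \ref{divide} for the trivial group gives $z_j\in\Cu(A)$ with
$\sum_jz_j\leq y$ and $\hat z_j\geq(p/k)\hat x'_j-\delta$.
If $\delta$ is small, $y'=\sum_j\alpha_{g_j}(z_j)\in\Cu(A)$ satisfies
$\hat y'\geq(1+\kappa)r$, while $y'\leq y$ in $\Cu(B)$.
Iterate until the lower bound exceeds $\rc(A)+1$.
This shows that $[1]\leq y$ in $\Cu(B)$ for every non-zero $y\in\Cu(A)$.
By outerness and \cite[Lemma 3.2]{K81}, every non-zero $b\in B_+$ Cuntz
dominates a non-zero element of $A_+$.
So $1\precsim b$, and $B$ is simple and purely infinite.

Suppose that $B$ is nuclear and $A$ has an invariant tracial state.
Then $B$ has an amenable trace.
In a regular representation it extends to a $B$-central state on
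$B(H\otimes\ell^2\Gamma)$, whose restriction to $\ell^\infty(\Gamma)$
is an invariant mean.
So if $\Gamma$ is not amenable and $B$ is nuclear, then $B$ is
a Kirchberg algebra. Such algebras absorb $\mathcal O_\infty$ \cite{KP},
and hence $\cZ$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Actions on Villadsen algebras}

This section contains the examples announced in the introduction.

\subsection{Optimality of the bound}

The construction below is an equivariant version of
J. Villadsen's construction in \cite{V}.
For $\Gamma=\Z$, every $n\in\N\cup\{\infty\}$ occurs.

\begin{theorem}\label{sharp}
Let $\Gamma$ be a countable, residually finite, amenable group.
Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be subgroups of finite index,
and put $n=\sup_k[\Gamma:\Lambda_k]$.
There are a unital simple AH algebra $A$ with a unique tracial state
and a strongly outer action $\alpha:\Gamma\curvearrowright A$ such that
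\[
\rc(A)=1,\quad \nu(\alpha)=n\quad\text{and}\quad
\rc(A\rtimes_\alpha\Gamma)=1/n.
\]
\end{theorem}
\begin{proof}
If $n<\infty$, we may assume that all $\Lambda_k$ coincide.
Put $\Omega_k=\Gamma/\Lambda_k$.
Let $(N_k)_k$ be a decreasing sequence of normal subgroups of finite index
with trivial intersection.

We define compact metric spaces $X_k$ with trivial $\Gamma$-action, and
Hermitian $\Gamma$-vector bundles $E_k$ of rank $r_k$ over them.
Writing $\End(E_k)$ for the algebra of bundle endomorphisms, we set
$A_k=C(\Omega_k)\otimes\End(E_k)$, with the diagonal action.
There is an evident covariant homomorphism
\[
\Pi_k:A_k\rtimes\Gamma\to\End(\ell^2(\Omega_k)\otimes E_k).
\]
Let $X_1$ be a point and $E_1=\C$.
Given $E_k$, choose a $1/k$-dense finite list $D_k$ of points of $X_k$,
with at least $k$ entries and repetitions allowed. Put
\[
V_k=\Bigl(\bigoplus_{x\in D_k}\ell^2(\Omega_k)\otimes(E_k)_x\Bigr)
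\otimes\ell^2(\Gamma/N_k),\quad d_k=\dim V_k.
\]
Let $\Gamma$ act diagonally on $V_k$, and let $\pi_k$ be the representation
of $A_k$ on the first factor given by $\Pi_k$. This is a covariant pair.
Let $L_k$ be the tautological line bundle over $\C P^{d_k}$.
Omitting pull-backs from the notation, define
\[
X_{k+1}=X_k\times\C P^{d_k},\quad E_{k+1}=E_k\oplus(L_k\otimes V_k),
\]
with the maximum metric on the product.
The map $a\mapsto a\oplus(1_{L_k}\otimes\pi_k(a))$ is
a unital equivariant embedding $A_k\to A_{k+1}$.
Let $(A,\alpha)$ be the inductive limit.

If $a\in A_j$ is non-zero, then $\pi_k(a)\neq0$ for large $k$,
and so $a$ is full in $A_{k+1}$. Hence $A$ is simple.
On the unit ball of $A_k$, any two tracial states of $A_{k+1}$ differ by
at most $2r_k/r_{k+1}\leq2/k$. Hence $A$ has a unique tracial state $\tau$.

Let $g\notin N_k$. Colouring the cycles of $g$ with three colours, we find
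a function $f_k$ from $\Gamma/N_k$ to the cube roots of unity
with $f_k(gx)\neq f_k(x)$ for all $x$.
Let $y_k\in A_{k+1}$ be zero on $E_k$ and multiplication by $f_k$
on $L_k\otimes V_k$. It commutes with $A_k$, and
$\lVert\alpha_g(y_k)-y_k\rVert_2^2=3d_k/r_{k+1}\to3$.
So $\alpha_g$ is not inner on $\pi_\tau(A)''$ for $g\neq1$.

The inclusions of $C(\Omega_j)$ in the centres of the $A_k$, $k\geq j$, give
a unital equivariant homomorphism $C(\Omega_j)\to A_\omega$.
Restricting characters to it shows $\nu(\alpha)\geq n$.
The radius of comparison of an AH algebra is at most half of the lower limit
of its dimension-rank ratios \cite[Section 5]{T09}.
Since $\dim X_k=2(r_k-1)$, we get $\rc(A)\leq1$.

For the lower bounds, write $E_k=\C\oplus F_k$,
where $F_k\cong\bigoplus_{j<k}L_j^{\oplus d_j}$.
The Euler class $\prod_{j<k}c_1(L_j)^{d_j}$ of $F_k$ is non-zero,
so $F_k$ has no trivial line subbundle.
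Let $p\in A_k$ be the projection onto the summand $\C$, and let $q=1-p$.
In $A_l$ with $l\geq k$, the range of $p$ contains a trivial line bundle,
while the range of $q$ lies in $F_l$. Thus $p\not\precsim q$ in $A$.
As $\tau(q)-\tau(p)=1-2/r_k$ and $k$ is arbitrary, $\rc(A)=1$.
If $n=\infty$, Theorem \ref{main} finishes the proof.

Suppose $n<\infty$, and let $e\in C(\Omega_k)$ be a minimal projection.
It has $n$ orthogonal translates, so covariance shows that
the rank $b_j$ of $\pi_j(eq)$ is at most $d_j/n$ for $j\geq k$.
The range of $\Pi_l(eq)$ is isomorphic to
\[
F_k\oplus\bigoplus_{k\leq j<l}L_j^{\oplus nb_j},
\]
and so it embeds in $F_l$.
The range of $\Pi_l(ep)$ contains a trivial line bundle.
Hence $ep\not\precsim eq$ in $A\rtimes_\alpha\Gamma=\lim_lA_l\rtimes\Gamma$.
Every tracial state of the crossed product takes the value
$(1-2/r_k)/n$ on $eq-ep$. Together with Theorem \ref{main}, this gives
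\[
1/n\leq\rc(A\rtimes_\alpha\Gamma)\leq1/\nu(\alpha)\leq1/n.\qedhere
\]
\end{proof}

For $n<\infty$ these crossed products are not $\cZ$-stable, by \cite{R04}.
For $n=\infty$ they are $\cZ$-stable, although $A$ is not.

\subsection{The remaining hypotheses}

The next example adapts the argument of J. Giol and D. Kerr \cite{GK}
to a simple coefficient algebra.
By Corollary \ref{outer>Z}, that algebra has infinite radius of comparison.

\begin{proposition}\label{infinite}
There are a unital simple AH algebra $A$ and an outer action
$\alpha:\Z\curvearrowright A$ with $\nu(\alpha)=\infty$
such that $A\rtimes_\alpha\Z$ is not $\cZ$-stable.
\end{proposition}
\begin{proof}
Let $\Z$ act on $Y=(S^2\times S^2)^\Z$ by the shift, and diagonally on
$X_k=(\Z/k!\Z)\times Y^{s_k}$. Put $A_k=C(X_k)\otimes M_{r_k}$,
where $r_1=s_1=1$ and the later values are defined as follows.
Periodic points are dense, so there is a finite invariant set $D_k\subset X_k$
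which is $1/k$-dense for the maximum metric.
Choose $m_k$ so large that
\[
s_{k+1}=m_ks_k\quad\text{and}\quad r_{k+1}=(m_k+\lvert D_k\rvert)r_k
\]
still satisfy $s_{k+1}/r_{k+1}>3/4$.
Let $A_k\to A_{k+1}$ be the direct sum of the pull-backs along the $m_k$
natural projections $X_{k+1}\to X_k$ and the evaluations at the points of $D_k$.
Let the generator of $\Z$ act on $A_k$ by the translation tensored with
$\Ad W_k$. Here $W_1=1$ and
$W_{k+1}=W_k^{\oplus m_k}\oplus(U_k\otimes W_k)$,
where $U_k$ is the permutation matrix of the action on $D_k$.
The connecting maps are equivariant, and the limit $A$ is simple.
As before, there are unital equivariant homomorphisms
$C(\Z/k!\Z)\to A_\omega$ for all $k$.
So $\alpha$ is outer and $\nu(\alpha)=\infty$.

Let $q\in M_4(A_1)$ be the rank two projection given by the Hopf bundles over
the two spheres at time $0$.
Over $X_k$, its range is the sum of $2s_k$ Hopf bundles, over distinct spheres
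at time $0$, and a trivial bundle of rank $2(r_k-s_k)<r_k/2$.

Suppose that $A\rtimes_\alpha\Z$ is $\cZ$-stable.
Then $1\precsim q$ there, by strict comparison \cite{R04}.
So for some $k,S\in\N$ there is a column
$x=\sum_{\lvert i\rvert\leq S}x_i\lambda_i$, with $x_i\in qA_k^4$,
such that $x^*x$ is invertible.
The regular representation shows that the matrix
\[
\bigl(\alpha_{-i}(x_{i-j})\bigr)_{1-S\leq i\leq3S,\ 1\leq j\leq2S}
\]
is injective at every point of $X_k$.
It embeds a trivial bundle of rank $2Sr_k$ in the range of
$\bigoplus_{i=1-S}^{3S}\alpha_{-i}(q)$.
This range is $G\oplus G'$, where $G$ is a sum of Hopf bundles over distinct
spheres and $G'$ is trivial of rank less than $2Sr_k$.
The complement of the embedded bundle has the same Chern classes as $G$,
but smaller rank.
This is impossible, because the top Chern class of $G$ is non-zero on
the product of the spheres involved.
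\end{proof}

\begin{remark}\label{lamp}
Outerness cannot simply be omitted from Corollary \ref{outer>Z}.
Take $\alpha:\Z\curvearrowright A$ from Theorem \ref{sharp} with $n=\infty$,
and let $\Gamma=(\Z/2\Z)\wr\Z$ act on $A$ through its quotient $\Z$.
There is still no finite orbit of characters, and
\[
A\rtimes\Gamma\cong\bigl(A\otimes C(\{0,1\}^\Z)\bigr)\rtimes\Z.
\]
The sequences with exactly one non-zero entry form a locally closed
discrete orbit. The corresponding subquotient is
$c_0(\Z,A)\rtimes\Z\cong A\otimes\mathcal K$.
Since $\cZ$-stability passes to ideals, quotients and hereditary subalgebras
\cite{TW}, the algebra $A\rtimes\Gamma$ is not $\cZ$-stable,
even though its radius of comparison is zero by Theorem \ref{main}.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{A} M. A. Asadi-Vasfi, The radius of comparison of the crossed product
by a tracially strictly approximately inner action, arXiv:2007.09783.

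\bibitem{AGP} M. A. Asadi-Vasfi, N. Golestani and N. C. Phillips,
The Cuntz semigroup and the radius of comparison of the crossed product by
a finite group, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{AHS} M. A. Asadi-Vasfi, I. Hirshberg and A. Seth, The radius of
comparison for actions of $\Z^d$ on simple AH algebras, arXiv:2503.05329.

\bibitem{AP} M. A. Asadi-Vasfi and N. C. Phillips, The dynamical radius of
comparison for $C^*$-dynamical systems, arXiv:2609.30211.

\bibitem{BH} B. Blackadar and D. Handelman, Dimension functions and traces on
$C^*$-algebras, J. Funct. Anal. 45 (1982).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter,
Nuclear dimension of simple $C^*$-algebras, Invent. Math. 224 (2021).

\bibitem{C74} A. Connes, Almost periodic states and factors of type III$_1$,
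J. Funct. Anal. 16 (1974).

\bibitem{C76} A. Connes, Classification of injective factors,
Ann. of Math. 104 (1976).

\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and
S. White, Regular simple nuclear $C^*$-algebras, arXiv:2610.09390.

\bibitem{G} E. Gardella, Equivariant $\cZ$-stability for amenable actions,
arXiv:2611.00995.

\bibitem{GGKNV} E. Gardella, S. Geffen, J. Kranz, P. Naryshkin and A. Vaccaro,
Tracially amenable actions and purely infinite crossed products,
Math. Ann. 390 (2024).

\bibitem{GHV} E. Gardella, I. Hirshberg and A. Vaccaro, Strongly outer actions of
amenable groups on $\cZ$-stable nuclear $C^*$-algebras,
J. Math. Pures Appl. 162 (2022).

\bibitem{GK} J. Giol and D. Kerr, Subshifts and perforation,
J. Reine Angew. Math. 639 (2010).

\bibitem{H83} U. Haagerup, All nuclear $C^*$-algebras are amenable,
Invent. Math. 74 (1983).

\bibitem{H14} U. Haagerup, Quasitraces on exact $C^*$-algebras are traces,
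C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{Hi} I. Hirshberg, Exotic circle actions on classifiable $C^*$-algebras,
arXiv:2308.06830.

\bibitem{KP} E. Kirchberg and N. C. Phillips, Embedding of exact $C^*$-algebras
in the Cuntz algebra $\mathcal O_2$, J. Reine Angew. Math. 525 (2000).

\bibitem{KR14} E. Kirchberg and M. R\o rdam, Central sequence $C^*$-algebras and
tensorial absorption of the Jiang-Su algebra, J. Reine Angew. Math. 695 (2014).

\bibitem{KR15} E. Kirchberg and M. R\o rdam, When central sequence
$C^*$-algebras have characters, Internat. J. Math. 26 (2015).

\bibitem{K81} A. Kishimoto, Outer automorphisms and reduced crossed products of
simple $C^*$-algebras, Comm. Math. Phys. 81 (1981).

\bibitem{Lo} T. A. Loring, \emph{Lifting solutions to perturbing problems in
$C^*$-algebras}, Amer. Math. Soc., 1997.

\bibitem{MS12} H. Matui and Y. Sato, Strict comparison and $\cZ$-absorption of
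nuclear $C^*$-algebras, Acta Math. 209 (2012).

\bibitem{MS14} H. Matui and Y. Sato, $\cZ$-stability of crossed products by
strongly outer actions II, Amer. J. Math. 136 (2014); arXiv:1205.1590.

\bibitem{O1} OpenAI, Equivariant Jiang-Su stability for amenable actions in the
unital stably finite case, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Tracial projection methods and uniform property Gamma,
preprint, 2026, github.com/openai/math.

\bibitem{O3} OpenAI, The Kirchberg-R\o rdam character criterion,
preprint, 2026, github.com/openai/math.

\bibitem{OPR} E. Ortega, F. Perera and M. R\o rdam, The corona factorization
property, stability, and the Cuntz semigroup of a $C^*$-algebra,
Int. Math. Res. Not. (2012).

\bibitem{OP} H. Osaka and N. C. Phillips, Stable and real rank for crossed
products by automorphisms with the tracial Rokhlin property,
Ergodic Theory Dynam. Systems 26 (2006).

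\bibitem{Oz} N. Ozawa, Dixmier approximation and symmetric amenability for
$C^*$-algebras, J. Math. Sci. Univ. Tokyo 20 (2013).

\bibitem{PR} J. A. Packer and I. Raeburn, Twisted crossed products of
$C^*$-algebras, Math. Proc. Cambridge Philos. Soc. 106 (1989).

\bibitem{Rob} L. Robert, The cone of functionals on the Cuntz semigroup,
Math. Scand. 113 (2013).

\bibitem{R04} M. R\o rdam, The stable and the real rank of $\cZ$-absorbing
$C^*$-algebras, Internat. J. Math. 15 (2004).

\bibitem{RW} M. R\o rdam and W. Winter, The Jiang-Su algebra revisited,
J. Reine Angew. Math. 642 (2010).

\bibitem{Sa} Y. Sato, Actions of amenable groups and crossed products of
$\cZ$-absorbing $C^*$-algebras, Adv. Stud. Pure Math. 80 (2019).

\bibitem{Sz} G. Szab\'o, Equivariant property (SI) revisited,
Anal. PDE 14 (2021).

\bibitem{SW24} G. Szab\'o and L. Wouters, Dynamical McDuff-type properties for
group actions on von Neumann algebras, J. Inst. Math. Jussieu 23 (2024).

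\bibitem{SW25} G. Szab\'o and L. Wouters, Equivariant property Gamma and the
tracial local-to-global principle for $C^*$-dynamics, Anal. PDE 18 (2025).

\bibitem{SWZ} G. Szab\'o, J. Wu and J. Zacharias, Rokhlin dimension for actions
of residually finite groups, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{Th} H. Thiel, Ranks of operators and pureness of $C^*$-algebras,
arXiv:2610.06761.

\bibitem{T06} A. S. Toms, Flat dimension growth for $C^*$-algebras,
J. Funct. Anal. 238 (2006).

\bibitem{T09} A. S. Toms, Comparison theory and smooth minimal $C^*$-dynamics,
Comm. Math. Phys. 289 (2009).

\bibitem{TWW} A. S. Toms, S. White and W. Winter, $\cZ$-stability and
finite-dimensional tracial boundaries, Int. Math. Res. Not. (2015).

\bibitem{TW} A. S. Toms and W. Winter, Strongly self-absorbing $C^*$-algebras,
Trans. Amer. Math. Soc. 359 (2007).

\bibitem{V} J. Villadsen, On the stable rank of simple $C^*$-algebras,
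J. Amer. Math. Soc. 12 (1999).

\end{thebibliography}

\end{document}
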